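# The Schur multiplier of the norm-one group of a p-adic division algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine $H^2(SL_1(D),\mathbb R/\mathbb Z)$ for every central division algebra $D$ over a $p$-adic field $F$, settling a problem left open by Prasad and Raghunathan in 1988. With two exceptions, which we also compute, it is the group of $p$-power roots of unity in $F$. The main step shows that all inner forms of $SL_n(F)$ have isomorphic continuous cohomology with $\mathbb Z/p^k$ coefficients in degrees at most $(n-1)[F:\mathbb Q_p]$.

## 1. Introduction

Let $F/\mathbb Q_p$ be an extension of finite degree $f$. Let $\mu(F)$ be its group of roots of unity, with $p$-primary part $\mu(F)_p$. All group cohomology is continuous.

Let $\mathbf G$ be an absolutely almost simple, simply connected $F$-group. The group $H^2(\mathbf G(F),\mathbb R/\mathbb Z)$ governs the topological central extensions of $\mathbf G(F)$. For isotropic $\mathbf G$ it is isomorphic to $\mu(F)$, by work of Moore, Matsumoto, Deodhar, Deligne, Prasad–Raghunathan and Prasad–Rapinchuk; see [Mo, Ma, PR1, PRa]. For anisotropic $\mathbf G$, the group $\mathbf G(F)$ is $SL_1(D)$ for a central division algebra $D$ of degree $n\ge2$. This case has remained open.

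### Previous results

- Prasad and Raghunathan [PR2] proved that $H^2(SL_1(D),\mathbb R/\mathbb Z)$ is a cyclic $p$-group of order at least $|\mu(F)_p|$, provided $(F,n)\ne(\mathbb Q_2,2)$. They proved that it vanishes if $\mu(F)_p=1$ and $(F,n)\neq(\mathbb Q_3,2)$. They also settled the case of local function fields.
- Ershov [Er] gave explicit upper bounds. Let $p^w$ be the $p$-part of the ramification index of $F$. The order is at most $p^{w+6}$ if $p\ge5$. It is at most $p^{w+1}$ if $p\ge4w+15$, and in certain Galois cases. This gives the exact order for special fields and large primes, notably when $F$ is cyclotomic, $p\ge19$, and $n$ is not a power of $p$.

### New results

**Theorem A.** *For every prime $p$, every $F$, and every central division algebra $D$ over $F$ of degree $n\geq 2$,*

$$
H^2(SL_1(D),\mathbb R/\mathbb Z)\cong
\begin{cases}
\mathbb Z/4\oplus\mathbb Z/2&\text{if }(F,n)=(\mathbb Q_2,2),\\
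\mathbb Z/3&\text{if }(F,n)=(\mathbb Q_3,2),\\
\mu(F)_p&\text{otherwise.}
\end{cases}
$$

This completes the determination of $H^2(\mathbf G(F),\mathbb R/\mathbb Z)$. It rests on a comparison that also holds in higher degrees.

**Theorem B.** *Let $B$ be a central simple $F$-algebra of degree $n$, and let $A\subset F^\times$ be a closed subgroup. Put*

$$G=\{g\in GL_n(F):\det g\in A\},\qquad G'=\{g\in B^\times:\operatorname{Nrd}g\in A\}.$$

*For all $k\ge1$ and all $i\le(n-1)f$, the groups $H^i(G,\mathbb Z/p^k)$ and $H^i(G',\mathbb Z/p^k)$ are finite and isomorphic.*

The isomorphisms in both theorems are of abstract groups. The exceptions in Theorem A show that the range in Theorem B cannot be enlarged in general.

Taking $F=\mathbb Q_p$ and $A=\mathbb Z_p^\times$ covers the Morava stabilizer groups at every prime. Their mod $p$ cohomology at primes that are large relative to $n$ is studied in [KS, DL].

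### Method

The strategy has a parallel in Knudson [Kn]. To bound $H^2$ of $SL_n(k[[T]])$ or $SL_n(\mathbb Z_p)$, he realizes the group as a completion of a discrete group. Then $H^2$ of the completion injects into $H^2$ of the discrete group, which is computed by $K_2$.

For $SL_1(D)$ we work with a stack. If $D$ has invariant $1/n$, the isomorphism of the Lubin–Tate and Drinfeld towers [Fa, SW] gives

$$[\Omega^{n-1}/SL_n(F)]\cong[\mathbb P^{n-1}/SL_1(D)],$$

where $\Omega^{n-1}$ is Drinfeld's space over $\mathbb C_p$. So $SL_1(D)$ is the profinite fundamental group of the left side. As in [Kn, Lemma 5.1], its $H^2$ injects into that of the stack. Moreover $H^2$ of $SL_n(F)$ is again computed by $K_2$, through Moore's theorem.

To treat every invariant and every degree in our range, we run this comparison in dual form, using compact supports on Grassmannians. The main estimate is Proposition 7: for $p$-torsion coefficients, the unstable locus has cohomological codimension at least $(n-1)f+2$.

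The two towers were applied to the cohomology of Morava stabilizer groups, with other coefficients, in [BSSW, B+]; see also [HM]. Comparing bundles of different degrees by modifications, and discarding the unstable locus, is a classical technique on algebraic curves. The algebra in §2 is in the spirit of [Ko, He].

Throughout, $\Lambda=\mathbb Z/p^k$. We fix $F\subset\mathbb C_p$ and an isomorphism $\mu_{p^k}(\mathbb C_p)\cong\Lambda$. Dimensions of Lie groups are over $\mathbb Q_p$.

## 2. Derived coinvariants

Let $L$ be a $p$-adic Lie group. Write $\Lambda[[L]]=\Lambda[L]\otimes_{\Lambda[K]}\Lambda[[K]]$ for its algebra of compactly supported measures, where $K$ is any compact open subgroup. It is free over $\Lambda[[K]]$ and over $\Lambda$. Smooth representations of $L$ over $\Lambda$ are $\Lambda[[L]]$-modules. For a complex $V$ of $\Lambda[[L]]$-modules, put

$$V_{hL}=\Lambda\otimes^{\mathbf L}_{\Lambda[[L]]}V,\qquad H_i(L)=H^{-i}(\Lambda_{hL}).$$

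The functor $(-)_{hL}$ preserves upper bounds on cohomological degree. For commuting actions of two groups, the two functors commute.

**Lemma 1.** *We have $\operatorname{Hom}_\Lambda(H_i(L),\Lambda)\cong H^i(L,\Lambda)$. These groups are finite if $L$ has a compact open normal subgroup with cyclic quotient.*

*Proof.* Since $\Lambda$ is self-injective, the left side is $\operatorname{Ext}^i_{\Lambda[[L]]}(\Lambda,\Lambda)$. Integrating cochains against the bar resolution $\Lambda[[L^{\bullet+1}]]$ gives a natural map from continuous cohomology to Ext.

If $L$ is compact, then $\Lambda[[L]]$ is noetherian [La]. Hence $\Lambda$ has a resolution by finitely generated free modules. This resolution computes both theories and shows finiteness.

In general, resolve the coefficients by the modules $\operatorname{Map}((L/K)^{m+1},\Lambda)$, $m\ge0$. This resolution has a continuous contraction. Shapiro's lemma, in both theories, reduces the comparison to the stabilizers, which are compact open. The finiteness assertion follows from Hochschild–Serre. ∎

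Let $\mathcal S(L)$ be the module of locally constant, compactly supported functions $L\to\Lambda$. Put $d=\dim L$.

**Lemma 2.** *For either translation action, $\mathcal S(L)_{hL}\cong\Lambda[d]$. Automorphisms of $L$ act on this copy of $\Lambda$ through a character $\chi_L$. The remaining translation action of $g\in L$ is by $\chi_L(\operatorname{conj}_g)$. If an automorphism $\alpha$ stabilizes a compact open subgroup, then $\chi_L(\alpha)=\det(d\alpha)\bmod p^k$.*

*Proof.* Take a uniform open subgroup $K$. Since $\mathcal S(L)=\Lambda[[L]]\otimes_{\Lambda[[K]]}\mathcal S(K)$, we have $\mathcal S(L)_{hL}=\mathcal S(K)_{hK}$.

By Lazard [La, V.2.4–2.5], $K$ is an orientable Poincaré group of dimension $d$, and $H_d(K,\mathbb Z_p)\otimes\mathbb Q\cong\bigwedge^d\operatorname{Lie}K$ naturally. Therefore

$$H^{-i}(\mathcal S(K)_{hK})\cong H^{d-i}(K,\mathcal S(K))\otimes H_d(K,\mathbb Z_p).$$

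This vanishes for $i\ne d$ and equals $H_d(K,\mathbb Z_p)/p^k$ for $i=d$. If $\alpha$ stabilizes a compact open subgroup, we can take $K$ to be $\alpha$-stable, which gives the determinant formula.

Finally, conjugation by $g$ on the pair $(L,\mathcal S(L))$ is the composite of the remaining translation and an inner automorphism of the pair. The latter acts trivially on homology. ∎

Call $L$ *oriented* if $\chi_L$ is trivial on inner automorphisms. We need two families of oriented groups.

**(O1)** The group $L=\mathbb Q_p^d$ is oriented. Moreover, $\Lambda$ has a bounded free resolution over $\Lambda[[L]]$. Indeed, $\Lambda=\varinjlim_m\Lambda[L/p^{-m}\mathbb Z_p^d]$, and we may take the mapping telescope of the Koszul resolutions of these modules.

**(O2)** For central simple $F$-algebras $B_1,\dots,B_s$, the group

$$L=\Big\{(g_i)\in\prod B_i^\times:\prod\operatorname{Nrd}g_i\in A\Big\}$$

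is oriented. Indeed, $\prod B_i^\times$ acts on $L$ by conjugation, with determinant one on $\operatorname{Lie}L$. An element that is compact modulo the centre stabilizes a compact open subgroup of $L$, so $\chi_L$ kills it. Such elements generate $\prod B_i^\times$. To see this, note that $GL_m(D)$ is generated by elementary matrices, $GL_m(\mathcal O_D)$, and a monomial matrix whose $m$-th power is a uniformizer of $D$.

## 3. Equivariant cohomology with compact supports

A *space* will mean a locally spatial diamond that is partially proper over $\operatorname{Spd}\mathbb C_p$. A *subspace* is a difference $Z_1\setminus Z_2$ of closed subsets that are stable under generization. Projective varieties and $\mathbb G_a$ are regarded as spaces. We abbreviate quasicompact to qc.

We use the following standard facts. They all hold for $p$-torsion coefficients.

- **(D1)** Étale sheaves on locally spatial diamonds have the same étale and v-cohomology. Étale cohomology turns cofiltered limits of spatial diamonds into colimits. Cohomology of qc quasiseparated v-stacks commutes with filtered colimits of sheaves. See [Sc, §§8, 14].
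- **(D2)** Spaces are quasiseparated, and their qc subsets have qc closure. Subspaces of a space are spaces. So are $L$-torsors, $\mathbb G_a$-torsors and projective bundles over a space. See [Sc, §§10, 11, 13, 18].
- **(D3)** Consider a projective variety of dimension $e$ over a complete algebraically closed extension of $\mathbb C_p$. Its analytic and algebraic étale cohomology with coefficients in $\Lambda$ agree [Hu, 3.7.2]. Overconvergent torsion étale sheaves on it have no cohomology above degree $2e$ ([Be, 4.2.6] and [Hu, §8.3]).

Let a $p$-adic Lie group $G$ act continuously on a space $X$. For a v-sheaf $\mathcal F$ of $\Lambda$-modules on $[X/G]$, put

$$\Gamma_c^{\rm sm}(X,\mathcal F)=\varinjlim_K\ \varinjlim_T\ \Gamma_T([X/K],\mathcal F).$$

Here $K$ runs over compact open subgroups of $G$, and $T$ runs over $K$-stable closed qc subsets of $|X|$. The symbol $\Gamma_T$ denotes sections vanishing off $T$. The result is a smooth representation of $G$.

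Let $\mathsf C_G(X,\mathcal F)$ be the right derived functor, and put $\mathsf C_G(X)=\mathsf C_G(X,\Lambda)$. For trivial $G$ we write $R\Gamma_c$ and $H^*_c$.

The closed sets $T=V\setminus V'$, with $V'\subset V$ qc open and $K$-stable, are cofinal. Indeed, a qc open has only finitely many $K$-translates, so every qc subset lies in a $K$-stable closed qc set $T_0$. Choose $K$-stable qc opens with

$$T_0\subset V_0,\qquad \overline{V_0}\subset V,\qquad V\setminus V_0\subset V'\subset V\setminus T_0.$$

Then $T=V\setminus V'$ is closed and contains $T_0$.

For such $T$, the complex $R\Gamma_T$ is the fibre of $R\Gamma([V/K],\mathcal F)\to R\Gamma([V'/K],\mathcal F)$. So (D1) gives two properties.

- **(C1)** The cohomology of $\mathsf C_G(X,-)$ commutes with filtered colimits. The same holds before taking the colimit over $K$.
- **(C2)** If $\mathcal F|_X$ is étale, then $H^i\mathsf C_G(X,\mathcal F)=H^i_c(X,\mathcal F)$.

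For (C2), use the Cartan–Leray spectral sequence $H^a(K,H^b(V,\mathcal F))\Rightarrow H^{a+b}([V/K],\mathcal F)$. Its terms with $a>0$ vanish in the colimit over $K$.

**Lemma 3.** *Let $q:X'\to X$ be a $G$-map of spaces. Assume that $q$ is an open immersion, or is v-locally a disjoint union of copies of the base. For an injective sheaf $I$ on $[X/G]$, the sheaf $q_!q^*I$ is $\Gamma_c^{\rm sm}$-acyclic, and*

$$\Gamma_c^{\rm sm}(X,q_!q^*I)=\Gamma_c^{\rm sm}(X',q^*I).$$

*Consequently $\mathsf C_G(X',q^*\mathcal F)=\mathsf C_G(X,q_!q^*\mathcal F)$ for every $\mathcal F$.*

*Proof.* Here $q_!$ is the exact left adjoint of $q^*$. On $[X/K]$ we have

$$q_!q^*I=\varinjlim_T q_*\underline\Gamma_T(q^*I),$$

where $T$ runs over the $K$-stable closed qc subsets of $|X'|$. To check this, evaluate on an affinoid perfectoid $S\to X$, chosen to split $q$ in the second case. Both sides are the sections of $I$ on $X'\times_XS$ with qc support. In the open case, each $T$ is closed in $X$ by partial properness, so these sections extend by zero.

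The functors $q^*$, $\underline\Gamma_T$ and $q_*$ have exact left adjoints, so every term of the colimit is injective. The term indexed by $T$ is supported on the qc closure of $q(T)$. Now apply (C1). ∎

**Lemma 4.**

(a) *A closed $G$-stable subspace $Z\subset X$ with complement $U$ gives an exact triangle $\mathsf C_G(U)\to\mathsf C_G(X)\to\mathsf C_G(Z)$.*

(b) *Let $X$ be a subspace of a projective variety of dimension $e$, and let $\mathcal F$ be an overconvergent étale sheaf of $\Lambda$-modules on $X$. Then $H^m_c(X,\mathcal F)=0$ for $m>2e$.*

*Proof.* Let $i:Z\to X$ and $j:U\to X$ be the inclusions. The map $i$ is qc, and its pullback to a geometric point is either an isomorphism or empty. Hence $i_*$ is exact on étale sheaves, $H_c^*(Z,-)=H_c^*(X,i_*-)$, and $i_*\Lambda=\Lambda/j_!\Lambda$.

By (C2), the restriction map $\mathsf C_G(X,\Lambda/j_!\Lambda)\to\mathsf C_G(Z)$ is an isomorphism. Lemma 3 now gives (a).

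For (b), the same identities for $i_*$ and $j_!$ let us extend $\mathcal F$ by zero to the projective variety. The extension is overconvergent, so (D3) applies. ∎

A torsor is called *$G$-equivariant* if $G$ acts on it compatibly with the base and commutes with the structure group.

**Lemma 5.**

(a) *If $Y\to X$ is a $G$-equivariant $\mathbb G_a$-torsor, then $\mathsf C_G(Y)\cong\mathsf C_G(X)[-2]$.*

(b) *If $G$ acts on a Grassmannian $\mathrm{Gr}$ of dimension $e$ through a continuous linear representation, then*

$$\mathsf C_G(\mathrm{Gr})\cong\bigoplus_{j=0}^e\Lambda^{b_j}[2j-2e]$$

*with trivial action. Here $b_j$ is the Betti number in degree $2e-2j$, so $b_0=1$.*

*Proof.* Let $\pi$ be the projectivization of a vector bundle of rank $m+1$ on a v-stack over $\mathbb C_p$. Powers of the Kummer class $\xi=c_1(\mathcal O(1))$ give a map

$$\bigoplus_{j=0}^m\Lambda[-2j]\longrightarrow R\pi_*\Lambda.$$

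It is an isomorphism. By (D1), it suffices to check this over geometric points $\operatorname{Spa}(C,C^+)$. Replacing $C^+$ by $\mathcal O_C$ does not change the cohomology of constant sheaves, and then (D3) applies. In particular, vector bundles on such stacks have Chern classes.

(a) The torsor defines an extension of $\mathcal O$ by $\mathcal O$ on $[X/G]$. Thus $Y$ is the complement of a section in an equivariant projective line bundle $\pi:\overline Y\to X$. Since $\pi$ is qc,

$$\mathsf C_G(\overline Y)=\mathsf C_G(X,R\pi_*\Lambda)=\mathsf C_G(X)\oplus\mathsf C_G(X)[-2].$$

Restriction to the section is the identity on the first summand. Apply Lemma 4(a).

(b) The tautological bundle descends to $[\mathrm{Gr}/G]$. Choose homogeneous polynomials in its Chern classes that restrict to a basis of $H^*(\mathrm{Gr},\Lambda)$. They are represented by $G$-invariant cocycles in $\mathsf C_G(\mathrm{Gr})$. These cocycles give the required quasi-isomorphism. ∎

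**Proposition 6.** *Let $L$ be oriented of dimension $d$, and let $Y\to X$ be a $G$-equivariant $L$-torsor of spaces. Assume that $L\cong\mathbb Q_p^d$, or that $X$ is a subspace of a projective variety. Then, in the derived category of $\Lambda[[G]]$-modules,*

$$\mathsf C_{G\times L}(Y)_{hL}\cong\mathsf C_G(X)[d].$$

*Proof.* We have $[X/G]=[Y/(G\times L)]$. The torsor gives an exact functor $V\mapsto\mathcal F_V$ from smooth representations of $L$ to sheaves on this stack, and this functor commutes with colimits. For $L_0\subset L$ compact open, it sends $\Lambda[L/L_0]$ to $q_!\Lambda$, where $q:Y/L_0\to X$. It follows that every $\mathcal F_V|_X$ is étale and overconvergent.

Put $\mathcal T=\mathcal F_{\mathcal S(L)}$, using left translation. Right translation makes $\mathcal T$ a sheaf of $\Lambda[[L]]$-modules. Choose an injective resolution $\Lambda\to I^\bullet$ on the stack. We have $\mathcal S(L)=\varinjlim_{L_0}\Lambda[L/L_0]$. So Lemma 3 and (C1) show that $\mathcal T\otimes I^\bullet$ is an acyclic resolution of $\mathcal T$, and that

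$$\Gamma_c^{\rm sm}(X,\mathcal T\otimes I^\bullet)=\varinjlim_{L_0}\Gamma_c^{\rm sm}(Y/L_0,I^\bullet)=\mathsf C_{G\times L}(Y).$$

This identification respects both actions. Call this complex $E$.

Let $R_\bullet$ be a free resolution of the right $\Lambda[[L]]$-module $\Lambda$. Let $R_{\le m}$ be its subcomplex in homological degrees at most $m$, where $m>d$. By (C1),

$$R_{\le m}\otimes_{\Lambda[[L]]}E\cong\mathsf C_G\big(X,R_{\le m}\otimes_{\Lambda[[L]]}\mathcal T\big).$$

By Lemma 2, the complex $R_{\le m}\otimes_{\Lambda[[L]]}\mathcal S(L)$ has at most two nonzero cohomology groups. In degree $-d$ it has the representation $\Lambda$, which is trivial because $L$ is oriented. In degree $-m$ it has some smooth representation $V_m$. We obtain maps

$$E_{hL}\longleftarrow R_{\le m}\otimes_{\Lambda[[L]]}E\longrightarrow\mathsf C_G(X)[d].$$

The second has fibre $\mathsf C_G(X,\mathcal F_{V_m})[m]$.

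If $L=\mathbb Q_p^d$, take $R_\bullet$ bounded, by (O1). Both maps are then isomorphisms for large $m$.

Otherwise, Lemma 4(b) places the cohomology of $E$ and of every $\mathsf C_G(X,\mathcal F_{V_m})$ in a fixed interval $[0,2e]$. Both maps are then isomorphisms on cohomology in degrees greater than $2e-m$. Letting $m$ grow shows that $E_{hL}$ has no cohomology below degree $-d$. Applying $\tau^{\ge-d}$ for one large $m$ finishes the proof. ∎

Define

$$\mathsf H_G(X)=\mathsf C_G(X)_{hG},\qquad \delta_G(X)=\sup\{i:H^i\mathsf H_G(X)\ne0\}.$$

In the situation of Proposition 6 we have $\mathsf H_G(X)[d]\cong(E_{hG})_{hL}$. By (C2), the underlying complex of $E_{hG}$ is $\mathsf H_G(Y)$. Hence

$$\delta_G(X)\le\delta_G(Y)+\dim L. \tag{1}$$

For a $G$-equivariant $\mathbb G_a$-torsor $Y\to X$, Lemma 5(a) gives

$$\delta_G(X)=\delta_G(Y)-2. \tag{2}$$

## 4. The unstable locus

For a perfectoid space $S$ over $\mathbb C_p$, let $\mathrm{FF}_S$ be the Fargues–Fontaine curve attached to $F$ and $S^\flat$. It contains $S$ as a Cartier divisor $\infty$ of degree one. For a bundle $\mathcal E$ on $\mathrm{FF}_{\mathbb C_p}$, let $BC(\mathcal E)$ be the v-sheaf $S\mapsto H^0(\mathrm{FF}_S,\mathcal E)$.

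We use the following results of [FF, KL], in the form given in [FS, §§II.2, III.5].

- **(V1)** Over a geometric point, every bundle is a direct sum of stable bundles $\mathcal O(\lambda)$. A semistable bundle of rank $n$ and degree $r$ has a central simple endomorphism algebra of degree $n$. Every such $F$-algebra occurs for some $0\le r<n$, and $r=1$ gives a division algebra.
- **(V2)** In families, the Harder–Narasimhan polygon is semicontinuous and invariant under generization. A family with constant polygon is pro-étale locally constant.
- **(V3)** Let $\mathcal E=\bigoplus\mathcal E_i$, with the $\mathcal E_i$ semistable of strictly decreasing slopes. Its automorphism sheaf is $U\rtimes\prod B_i^\times$, where $B_i=\operatorname{End}\mathcal E_i$. The group $U$ is an iterated extension of the groups $BC(\mathcal E_j^\vee\otimes\mathcal E_i)$ for $i<j$.
- **(V4)** We have $BC(\mathcal O)=\underline F$. For bundles with nonnegative slopes, $H^1$ vanishes v-locally on $S$.

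For each bundle $\mathcal E$ on $\mathrm{FF}_{\mathbb C_p}$, fix an isomorphism $\det\mathcal E\cong\mathcal O(\deg\mathcal E\cdot\infty)$. Let $J(\mathcal E)$ be the sheaf of automorphisms with determinant in $A$. For semistable $\mathcal E$, it is an oriented $p$-adic Lie group by (O2).

Fix $0<r<n$ and put $e=r(n-r)$. A *modification* will mean an injection of rank $n$ bundles whose cokernel is a rank $r$ vector bundle on the divisor $\infty$.

Modifications with source $\mathcal E$ are parametrized by the Grassmannian $\mathrm{Gr}^+(\mathcal E)$ of $r$-planes in $\mathcal E(\infty)|_\infty$. Those with target $\mathcal E'$ are parametrized by the Grassmannian $\mathrm{Gr}^-(\mathcal E')$ of rank $r$ quotients of $\mathcal E'|_\infty$; see [SW, Lecture 19]. Both have dimension $e$, and they have the same Betti numbers.

By (V2), the polygon of the varying bundle stratifies each Grassmannian into subspaces. There are finitely many strata, since the slopes are bounded. The semistable stratum is open. We indicate a stratum by a superscript.

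Suppose that $\deg\mathcal E'=\deg\mathcal E+r$. A modification $u:\mathcal E\to\mathcal E'$ induces an isomorphism $(\det\mathcal E)(r\infty)\cong\det\mathcal E'$, and hence a section $\det u$ of $\underline{F^\times}$. Let $M(\mathcal E,\mathcal E')$ be the sheaf of modifications with $\det u\in A$. There are maps

$$\mathrm{Gr}^+(\mathcal E)^{\mathcal E'}\longleftarrow M(\mathcal E,\mathcal E')\longrightarrow\mathrm{Gr}^-(\mathcal E')^{\mathcal E}. \tag{3}$$

The left map is a $J(\mathcal E')$-torsor, the right map is a $J(\mathcal E)$-torsor, and the two actions commute. Indeed, (V2) locally identifies the varying bundle with the fixed one. The determinant can then be adjusted, because the reduced norm of a central simple $F$-algebra is surjective and has continuous local sections.

**Proposition 7.** *Let $\mathcal E$ be semistable of rank $n$, and put $G=J(\mathcal E)$. Let $Z$ be the non-semistable locus in $\mathrm{Gr}^+(\mathcal E)$ or in $\mathrm{Gr}^-(\mathcal E)$. Then*

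$$\delta_G(Z)\le 2e-(n-1)f-2.$$

*Proof.* The two cases are symmetric, so consider $\mathrm{Gr}^+$. By Lemma 4(a), it suffices to prove the bound for a single stratum $Z'=\mathrm{Gr}^+(\mathcal E)^{\mathcal E'}$, with $\mathcal E'$ not semistable.

Write $\mathcal E'=\bigoplus_{i=1}^s\mathcal E_i$ as in (V3), with ranks $n_i$. Since $s\ge2$,

$$N:=\sum_{i<j}n_in_j\ge n-1,\qquad a:=\sum_{i<j}\deg(\mathcal E_j^\vee\otimes\mathcal E_i)\ge1.$$

*Step 1: the total space.* Put $M=M(\mathcal E,\mathcal E')$. By (3), it is a $G$-torsor over an open subspace $W$ of $\mathrm{Gr}^-(\mathcal E')$. Proposition 6, with structure group $G$ and no additional action, gives $\mathsf H_G(M)\cong R\Gamma_c(W,\Lambda)[\dim G]$. By Lemma 4(b),

$$\delta_G(M)\le2e-\dim G. \tag{4}$$

*Step 2: the structure group.* Every bundle $\mathcal F$ with positive slopes, of rank $h$ and degree $c$, has a chain of subsheaves

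$$\mathcal O^h=\mathcal F_0\subset\mathcal F_1\subset\dots\subset\mathcal F_c=\mathcal F$$

with nonnegative slopes and with successive quotients $\infty_*\mathbb C_p$. By (V1), it suffices to construct this for $\mathcal F=\mathcal O(c/h)$. That bundle is the pushforward of $\mathcal O(c\infty')$ from the unramified degree $h$ cover of the curve, where $\infty'$ lies above $\infty$. Take the pushforwards of $\mathcal O(j\infty')$ for $0\le j\le c$.

By (V4), $BC(\mathcal F)$ is therefore an iterated extension of $\underline F^h$ and $c$ copies of $\mathbb G_a$. Together with (V3), this gives a subnormal series

$$J(\mathcal E')=J_0\supset J_1\supset\dots\supset J_t=1$$

with the following quotients:

- the first, $L=J_0/J_1$, is a group of type (O2);
- exactly $a$ of the others are $\mathbb G_a$;
- the rest are $\mathbb Q_p$-vector spaces, of total dimension $fN$.

Note that $\dim G-\dim L=f(n^2-\sum n_i^2)=2fN$.

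*Step 3: descent.* The map $M\to Z'$ is the composite of the $G$-equivariant torsors $M/J_{i+1}\to M/J_i$. All terms are spaces by (D2). The $L$-torsor has base $Z'$, which is a subspace of a Grassmannian. So (1) or (2) applies at every step. Using (4), we get

$$\delta_G(Z')\le(2e-\dim G)+\dim L+fN-2a=2e-fN-2a.$$

This is at most $2e-(n-1)f-2$. ∎

## 5. Proof of Theorem B

We may assume that $B$ is not split. Take $\mathcal E=\mathcal O^n$. Take $\mathcal E'$ semistable of rank $n$ and degree $r$, with $0<r<n$ and $\operatorname{End}\mathcal E'=B$. Then $J(\mathcal E)=G$ and $J(\mathcal E')=G'$.

Let $X\subset\mathrm{Gr}^+(\mathcal E)$ and $X'\subset\mathrm{Gr}^-(\mathcal E')$ be the semistable loci, and put $M=M(\mathcal E,\mathcal E')$. Applying Proposition 6 to both torsors in (3) gives

$$\mathsf H_G(X)[\dim G']\cong\big(\mathsf C_{G\times G'}(M)_{hG'}\big)_{hG}\cong\mathsf H_{G'}(X')[\dim G].$$

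Since $\dim G=\dim G'$, we obtain

$$\mathsf H_G(X)\cong\mathsf H_{G'}(X'). \tag{5}$$

Let $Z$ be the complement of $X$, and let $i\le(n-1)f$. By Proposition 7, $\mathsf H_G(Z)$ has no cohomology in degrees $2e-i-1$ and $2e-i$. Lemmas 4(a) and 5(b) then give

$$H^{2e-i}\mathsf H_G(X)\cong H^{2e-i}\mathsf H_G(\mathrm{Gr}^+(\mathcal E))\cong\bigoplus_{j=0}^eH_{i-2j}(G)^{b_j}.$$

The same holds for $G'$ and $X'$. By (5),

$$H_i(G)\oplus\bigoplus_{j=1}^eH_{i-2j}(G)^{b_j}\ \cong\ H_i(G')\oplus\bigoplus_{j=1}^eH_{i-2j}(G')^{b_j} \tag{6}$$

for all $i\le(n-1)f$.

First apply (6) with $r=1$. The algebra is then a division algebra, so the right side is finite by Lemma 1. Thus $H_i(G)$ is finite in our range. It follows that both sides of (6) are finite for every $r$.

Finite abelian groups can be cancelled from direct sums. Induction on $i$ therefore gives $H_i(G)\cong H_i(G')$ in our range. Dualizing with Lemma 1 proves the theorem. ∎

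## 6. Proof of Theorem A

Take $A=\{1\}$, so that $G=SL_n(F)$ and $G'=SL_1(D)$. The profinite group $G'$ has a normal pro-$p$ subgroup with cyclic quotient of order prime to $p$. Hence, as in [PR2, 2.0–2.1],

$$H^2(G',\mathbb R/\mathbb Z)\cong H^2(G',\mathbb Q_p/\mathbb Z_p)=:\Sigma.$$

The group $G$ is perfect. Theorem B in degree one therefore gives $H^1(G',\mathbb Q_p/\mathbb Z_p)=0$. Consequently

$$\Sigma[p^k]\cong H^2(G',\Lambda). \tag{7}$$

By Moore and Matsumoto [Mo, Ma], the universal topological central extension of $SL_n(F)$ has kernel $\mu(F)$. Thus

$$H^2(G,\Lambda)\cong\operatorname{Hom}(\mu(F),\Lambda). \tag{8}$$

If $(n-1)f\ge2$, Theorem B identifies (7) with (8) for every $k$. This proves $\Sigma\cong\mu(F)_p$.

### Quaternion algebras over $\mathbb Q_p$

It remains to treat $F=\mathbb Q_p$ and $n=2$. Here $r=e=1$.

We have $X'=\mathbb P^1$, because $\mathcal O(1/2)$ contains no line bundle of positive degree. The space $X$ is Drinfeld's half-plane. Its complement is $Z=\mathbb P^1(\mathbb Q_p)=G/P$, where $P$ is the upper triangular subgroup.

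We have $H_1(G)=0$, and $\delta_G(Z)\le-1$ by Proposition 7. So Lemma 4(a), Lemma 5(b) and (5) give an exact sequence

$$H_3(G)\xrightarrow{\ \rho\ }H^{-1}\mathsf H_G(Z)\to H_2(G')\oplus\Lambda\to H_2(G)\oplus\Lambda\to0.$$

Split off the free quotient $\Lambda$ and cancel it. This shows that $H_2(G')$ is isomorphic to a group $E$ in an exact sequence

$$0\to\operatorname{coker}\rho\to E\to H_2(G)\to0. \tag{9}$$

**Lemma 8.** *We have $H^{-1}\mathsf H_G(Z)\cong\Lambda/24\Lambda$. The map $\rho$ is killed by $m=|\mu(\mathbb Q_p)|$.*

*Proof.* We have $\mathsf C_G(Z)=\mathcal S(G/P)$, the locally constant functions on $G/P$.

Let $G$ act on $\mathcal S(G)$ by left translation, and let $P$ act by right translation. A continuous section of $G\to G/P$ identifies $\mathcal S(G)$ with $\mathcal S(G/P)\otimes\mathcal S(P)$. By Lemma 2, $\mathcal S(G)_{hP}$ is the representation of $G$ induced from $\chi_P$, placed in degree $-2$. Twisting the $P$-action by the appropriate character $\psi=\chi_P^{\pm1}$ gives

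$$(\mathcal S(G)\otimes\psi)_{hP}\cong\mathcal S(G/P)[2].$$

Apply $(-)_{hG}$. Since $G$ is oriented of dimension three, we obtain $\psi_{hP}[3]\cong\mathsf H_G(Z)[2]$. Therefore

$$H^{-1}\mathsf H_G(Z)\cong\Lambda/(\chi_P(g)-1:g\in P).$$

By conjugation, $\chi_P$ extends to the upper triangular subgroup of $GL_2(\mathbb Q_p)$. It is trivial on scalars and on unipotent matrices. So its value on $\operatorname{diag}(x,x^{-1})$ is the square of its value on $\operatorname{diag}(x,1)$. For $x\in\mathbb Z_p^\times$, this square is $x^2$ by Lemma 2. Hence $\chi_P(P)=(\Lambda^\times)^2$. The elements $u^2-1$ with $u\in\Lambda^\times$ generate the ideal $24\Lambda$. This proves the first assertion.

By the construction in Lemma 5(b), the map $\rho$ is induced by the class $\xi=c_1(\mathcal O(1))$ on $[Z/G]=[\operatorname{Spd}\mathbb C_p/P]$. On this stack, $\mathcal O(1)$ is given by the character $\operatorname{diag}(x,x^{-1})\mapsto x^{\pm1}$.

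The $m$-th power of this character factors through $\mathbb Q_p^\times/\mu(\mathbb Q_p)\cong\mathbb Z\times\mathbb Z_p$. The continuous $\mathbb C_p^\times$-valued characters of that group form the divisible group $\mathbb C_p^\times\times(1+\mathfrak m_{\mathbb C_p})$. So $\mathcal O(m)$ is a $p^k$-th power on $[Z/G]$. Hence $m\xi=0$ there, and $m\rho=0$. ∎

We now combine (7), (8), (9) and Lemma 8.

- **If $p\ge5$,** both ends of (9) vanish. Hence $\Sigma=0$, and $\mu(\mathbb Q_p)_p$ is also trivial.
- **If $p=3$,** then $H_2(G)=0$. Since $m=2$, we have $\rho=0$. Hence $\Sigma\cong\mathbb Z/3$.
- **If $p=2$,** take $k\ge3$. Then $H_2(G)\cong\mathbb Z/2$, and $\operatorname{coker}\rho$ is cyclic of order $4$ or $8$.

In the last case it suffices to prove that $4\Sigma=0$. This forces $\operatorname{coker}\rho\cong\mathbb Z/4$ and $E\cong\mathbb Z/4\oplus\mathbb Z/2$ for every $k\geq 3$.

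So let $p=2$, and let $\mathfrak P$ be the maximal ideal of $\mathcal O_D$. Put $K=G'\cap(1+\mathfrak P^3)$. This pro-$2$ group is torsion-free, since it does not contain $-1$, the only involution of $D^\times$.

The group $(\mathcal O_D/\mathfrak P^3)^\times$ has order $48$, and the reduced norm modulo $4$ is a nontrivial character of it. Hence $[G':K]\le24$. The Hurwitz units form a subgroup $\Gamma\subset G'$ of order $24$, with $\Gamma/\{\pm1\}\cong A_4$. It follows that $G'=K\rtimes\Gamma$.

The group $K$ is an orientable Poincaré group of dimension three with perfect Lie algebra. So $H^2(K,\mathbb Q_2/\mathbb Z_2)$ is dual to $\operatorname{Hom}(K,\mathbb Z_2)=0$. Also $H^2(\Gamma,\mathbb Q_2/\mathbb Z_2)=0$, because $\Gamma$ acts freely on the $3$-sphere. By Hochschild–Serre, $\Sigma$ embeds in $H^1(\Gamma,V)$, where $V=\operatorname{Hom}(K,\mathbb Q_2/\mathbb Z_2)$.

A $\Gamma$-invariant element of $V$ extends to a character of $G'$, so $V^\Gamma=0$. The central element $-1$ acts trivially on $V$. Inflation–restriction now gives

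$$0\to H^1(A_4,V)\to H^1(\Gamma,V)\to\operatorname{Hom}(\{\pm1\},V^\Gamma)=0.$$

The group $H^1(A_4,V)$ is $2$-primary and killed by $12$, so it is killed by $4$. Thus $4\Sigma=0$, which completes the proof of Theorem A. ∎
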